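\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{stmt}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Ag}{\mathcal{A}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hgt}{ht}

\title{Viehweg hyperbolicity for curves and abelian varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

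\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a normal projective variety over an algebraically closed field of characteristic $p>0$, and let $D$ be a reduced divisor on $X$. Suppose that $X\setminus D$ carries a smooth family which is tamely ramified along $D$ and has \emph{maximal variation}. The analogue of Viehweg's hyperbolicity conjecture asks whether $K_X+D$ is big.

We prove that it is, for every $p$ and in every dimension, when the fibres are curves of genus at least $2$. The same holds when the fibres are abelian varieties, provided that the variation is maximal up to isogeny; this proviso is automatic if the generic fibre is ordinary. When the abelian varieties have a sufficiently high level structure, $K_X$ itself is big.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a normal projective variety of dimension $n\ge1$ over an algebraically closed field $k$, and let $D\subset X$ be a reduced divisor. Say that $(X,D)$ is \emph{of log general type} if $K_X+D$ is big; when $X$ is smooth and $D$ has normal crossings, this is the usual condition on $X\setminus D$. Viehweg's hyperbolicity conjecture predicts that it holds whenever $X\setminus D$ carries a smooth family of canonically polarized varieties with maximal variation. Our subject is this prediction in characteristic $p>0$, for families of curves and for the parallel case of abelian varieties.

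Over the complex numbers, Zuo \cite{Zuo} treated variations of Hodge structure, and hence abelian varieties. Viehweg and Zuo \cite{VZ} produced big subsheaves in symmetric powers of $\Omega_X(\log D)$, and Campana and P\u aun \cite{CP} deduced the conjecture from a generic semipositivity theorem. Extending work of Nadel \cite{Nadel}, Brunebarbe \cite{Br} showed that all subvarieties of the Siegel variety $\Ag_{g,N}$ are of general type once the level $N$ is large.

In characteristic $p$ generic semipositivity fails; see \cite{La15}. Szpiro \cite{Sz} proved the statement for semistable families of curves when $n=1$. For abelian varieties it is false as it stands, since Moret-Bailly \cite{MB} found non-isotrivial abelian surfaces over $\mathbf P^1$. Alexandre \cite{Al} took up the question of which subvarieties of $\Ag_{g,N}$ are of log general type. He showed, for $p\ge g^2+3g+1$, that this is so for smooth subvarieties of codimension at most $g-1$ of a toroidal compactification which meet the boundary in a normal crossing divisor. The recent preprint \cite{Ktriv} also concerns hyperbolicity of moduli spaces in characteristic $p$; I have not had access to its text, and cannot exclude an overlap with it.

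The results below hold in all dimensions, need neither resolution of singularities nor a lifting to characteristic $0$, and allow the moduli map to be inseparable. Their common source is a criterion for bigness, Theorem \ref{criterion}, which takes the place of generic semipositivity. It considers all purely inseparable quotients $Y$ of $X$ at once. If $K_X+D$ is not big, successive quotients by foliations drive the ratio of the log canonical degree of $Y$ to a suitable height to $-\infty$, whereas that ratio is bounded below.

Section \ref{sec:prelim} sets up the slope theory and proves the criterion. Section \ref{sec:families} supplies the inequalities needed to apply it: positivity of quadratic differentials for curves (\ref{quadratic}), and a Szpiro-type inequality in an isogeny class for abelian varieties (\ref{szpiro}). For $n=1$, bounds on the least height in a $p$-power isogeny class are already known; see \cite{Hodge} and the work quoted there.

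The main results are in \S\ref{sec:main}. Theorem \ref{main-curves} states that $K_X+D$ is big for a tame family of curves of maximal variation. Theorem \ref{main-abelian} states the same for a tame family of abelian varieties of maximal variation up to isogeny, and shows that $K_X$ is big in the presence of a high level structure. In particular, for every $p$ and in every codimension, a subvariety of $\Ag_{g,N}$ which meets the ordinary locus is of log general type, and is of general type if $N\ge N_0(g,p)$. Finally, Theorem \ref{small-codim} extends Alexandre's theorem to singular subvarieties and to $p\ge g+3$. Canonically polarized fibres of dimension greater than $1$ are not treated.

\section{Preliminaries}\label{sec:prelim}

\subsection{Degree functions}

From now on $k$ has characteristic $p>0$, and $K=k(X)$. Divisors are Weil divisors. Sheaves, models and morphisms on $X$ need only be defined outside a closed subset of codimension $2$. Fix an ample divisor $\Theta$. A divisor $L$ is \emph{big} if $mL-\Theta$ is linearly equivalent to an effective divisor for some $m\ge1$.

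A \emph{degree function} is a non-zero homomorphism $d:\Cl(X)\to\R$ which is non-negative on effective divisors.

\begin{stmt}\label{duality}
If $d(L)>0$ for every degree function $d$, then $L$ is big.
\end{stmt}

\begin{proof}
For $L'\in\Cl(X)\otimes\Q$ let $s(L')$ be the infimum of the $t\in\Q$ for which $t\Theta-L'$ is effective. Such $t$ exist, and intersecting with $\Theta^{n-1}$ shows that $s$ is finite and that $s(\pm\Theta)=\pm1$. The function $s$ is sublinear. If $L$ is not big, then $s(-L)\ge0$. The Hahn--Banach theorem gives a $\Q$-linear real-valued function $d\le s$ with $d(-L)=s(-L)$. Then $d(\Theta)=1$, and $d(-L')\le s(-L')\le 0$ for effective $L'$. Thus $d$ is a degree function with $d(L)\le0$.
\end{proof}

Until \S\ref{sec:main} we fix a degree function $d$. The \emph{height} $\hgt(f)$ of $f\in K^\times$ is the degree of its polar divisor $(f)_\infty$.

\begin{stmt}\label{positive-height}
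If $f_1,\dots,f_n$ is a transcendence basis of $K/k$, then $\sum\hgt(f_i)>0$.
\end{stmt}

\begin{proof}
Choose a prime divisor $P$ with $d(P)>0$. If every $f_i$ has height $0$, then the polar divisor of a non-zero polynomial in the $f_i$ has degree $0$, and hence so does its divisor of zeros. The valuation at $P$ is then trivial on $k(f_1,\dots,f_n)$, and so on $K$, which is absurd.
\end{proof}

\subsection{Slopes}

By a \emph{bundle} we mean a locally free sheaf in codimension $1$. We view it as a $K$-vector space with a lattice at each prime divisor. Subspaces and quotients receive the induced lattices, and a morphism is a linear map preserving the lattices. Put $\deg E=d(c_1(E))$ and $\mu(E)=\deg E/\dim E$. If $E\to E'$ is a generically bijective morphism, then $\deg E\le\deg E'$.

Let $K_\infty$ be the perfect closure of $K$. For each power $q$ of $p$, the function $d$ extends uniquely, compatibly with pullback, to the normalization of $X$ in $K^{1/q}$. So we may speak of bundles over $K_\infty$ and of their degrees. \emph{Semistability and slopes will always be taken over $K_\infty$}; this is usually called strong semistability. The Frobenius pullback $E\mapsto E^{(q)}$ multiplies all slopes by $q$. Subspaces of $E$ defined over $K^{1/q}$ correspond to subspaces of $E^{(q)}$ defined over $K$.

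The next two statements are due, for the usual degree, to Langer \cite{La04} and to Ramanan and Ramanathan \cite{RR}; for general degrees compare \cite{CM}, \cite{JLR}. We include the arguments in the form that we need.

\begin{stmt}\label{HN}
Every bundle $E$ over $K_\infty$ has a Harder--Narasimhan filtration: its layers are semistable, with strictly decreasing slopes.
\end{stmt}

\begin{proof}
Since $E$ embeds in a sum of line bundles, the supremum $\mu$ of the slopes of its subspaces is finite. Let $r$ be the largest dimension in which the supremum is still $\mu$. Choose $\epsilon>0$ so that subspaces of larger dimension have slope at most $\mu-\epsilon$. If $S\ne S'$ both had dimension $r$ and slope greater than $\mu-\epsilon/2$, we would get
\[
\deg(S+S')\ge\deg S+\deg S'-\deg(S\cap S')>\mu\dim(S+S')-r\epsilon,
\]
contrary to the choice of $\epsilon$. So there is just one such $S$, and its slope is $\mu$. It is semistable and all subspaces of $E/S$ have slope less than $\mu$. Now use induction on $\dim E$.
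\end{proof}

Write $\mu_{\max}$ and $\mu_{\min}$ for the extreme slopes. As usual, a morphism $E\to E'$ vanishes if $\mu_{\min}(E)>\mu_{\max}(E')$, and if it is generically surjective then $\mu_{\min}(E')\ge\mu_{\min}(E)$.

\begin{stmt}\label{tensor}
A tensor product of semistable bundles is semistable. Hence $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products.
\end{stmt}

\begin{proof}
Let $E_1,E_2$ be semistable of dimensions $r_1,r_2$, and let $S\subset E_1\otimes E_2$ have dimension $r$. Consider the line $\det S$ in $W=\bigwedge^r(E_1\otimes E_2)$ and the group $\SL(E_1)\times\SL(E_2)$. Let $\tau$ be Kempf's optimal cocharacter if the line is unstable, and the trivial one otherwise. It can be chosen over $K_\infty$, since this field is perfect \cite{Kempf}. It defines filtrations by weights $\ge a$ on $E_j$ and on $W$. Let $x\in\gr_mW$ be the leading term of $\det S$.

Choose bases adapted to $\tau$. By \cite{RR}, Prop.~1.12, there is a homogeneous polynomial $f$ on $\gr_mW$, with coefficients in $k$ and of degree $e>0$, such that $f(x)\ne0$ and $f$ is semi-invariant under $\prod_{j,a}\GL(\gr_aE_j)$ with character
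\[
\prod_{j,a}(\det\gr_aE_j)^{er/r_j+ta}\qquad\text{for some }t\ge0.
\]
Thus $f$ defines a non-zero morphism from $(\det S)^{\otimes e}$ to the line bundle displayed. Since $\sum_a a\dim\gr_aE_j=0$ and $E_j$ is semistable, summation by parts gives $\sum_a a\deg\gr_aE_j\le0$. Hence $e\deg S\le er(\mu(E_1)+\mu(E_2))$.
\end{proof}

\subsection{Inseparable quotients}

Fix a reduced divisor $D$ on $X$. A \emph{quotient} of $X$ is a normal variety $Y$ with a finite, surjective, purely inseparable $k$-morphism $X\to Y$; thus $K^q\subset k(Y)\subset K$ for some $q$. We measure divisors on $Y$ by pulling them back to $X$. Let $D_Y$ be the reduced image of $D$, let $T_Y$ be the bundle of derivations tangent to $D_Y$, and put
\[
\kappa(Y)=d(K_Y+D_Y)=-\deg T_Y.
\]
A \emph{foliation} on $Y$ is a $k(Y)$-subspace $\FF\subset T_Y$ closed under brackets and $p$-th powers; we allow $0$ and $T_Y$. Its field of constants contains $k(Y)^p$ and is the function field of a quotient $Y/\FF$. Put
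\[
c(\FF)=-\deg(T_Y/\FF)\qquad\text{and}\qquad\delta(Y)=\sup_\FF c(\FF).
\]
Then $0\le\delta(Y)<\infty$.

\begin{stmt}\label{canonical}
$\kappa(Y/\FF)=p\,\kappa(Y)-(p-1)\,c(\FF)$.
\end{stmt}

\begin{proof}
Write $\pi:Y\to Y'=Y/\FF$, and let $\FF_0$ be the saturation of $\FF$ in the ordinary tangent sheaf. By \cite{Ek}, Cor.~3.4, we have $\pi^*K_{Y'}=K_Y-(p-1)c_1(\FF_0)$.

Let $P$ be a component of $D_Y$, with image $P'$, and let $R'\subset R$ be the local rings. The lattice of $\FF_0$ at $P$ is $\Der_{R'}R$, and $\pi^*P'$ is $P$ or $pP$. In the first case $R'$ contains a uniformizer of $R$, so $\FF=\FF_0$ at $P$. In the second case a uniformizer $t$, together with lifts of a $p$-basis of the residue extension, is a $p$-basis of $R$ over $R'$. Then $\partial/\partial t\in\FF_0$, and $\FF$ has colength $1$ in $\FF_0$ at $P$. Therefore
\[
\pi^*(K_{Y'}+D_{Y'})=K_Y+D_Y-(p-1)c_1(\FF).
\]
It remains to note that $\deg\FF=c(\FF)-\kappa(Y)$.
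\end{proof}

\begin{stmt}\label{lower}
If $f_1,\dots,f_n$ is a transcendence basis of $k(Y)/k$, separating or not, then $\kappa(Y)\ge-2\sum\hgt(f_i)$.
\end{stmt}

\begin{proof}
Put $s=\sum\hgt(f_i)$. The $df_i$ define a morphism $T_Y\to\bigoplus_i\OO(2(f_i)_\infty)$. Its kernel $\FF$ is a foliation, and $T_Y/\FF$ maps generically bijectively to a sum of some of the summands. Hence $c(\FF)\ge-2s$. If $\FF=0$, this is the assertion. Otherwise $k(Y/\FF)$ is a proper subfield of $k(Y)$ containing the $f_i$. By induction on $[k(Y):k(f_1,\dots,f_n)]$ we have $\kappa(Y/\FF)\ge-2s$, and \ref{canonical} gives $p\,\kappa(Y)\ge-2ps$.
\end{proof}

The following is a variant of an argument of Mehta and Ramanathan \cite{MR}, with $\delta(Y)$ in place of the maximal slope of the cotangent bundle.

\begin{stmt}\label{gap}
\emph{(a)} Let $S,Q$ be bundles on $Y$. If there is a non-zero morphism $T_Y\to\Hom(S,Q)$ whose kernel is a foliation, then $\mu_{\min}(S)-\mu_{\max}(Q)\le\delta(Y)$.

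\emph{(b)} Let $E$ be a bundle on $Y$, and let $S$ be a step of its Harder--Narasimhan filtration. If $\mu_{\min}(S)-\mu_{\max}(E/S)>\delta(Y)$, then $S$ is defined over $k(Y)$.
\end{stmt}

\begin{proof}
For (a), we may suppose that the difference $\gamma$ of slopes is positive. By \ref{tensor}, the image of $T_Y$ has slope, and hence degree, at most $-\gamma$. So the kernel $\FF$ has $c(\FF)\ge\gamma$.

For (b), let $q$ be least such that $S^{(q)}\subset E^{(q)}$ is defined over $k(Y)$. If $q>1$, then by Cartier descent $S^{(q)}$ is not stable under the canonical connection of $E^{(q)}$. The second fundamental form $T_Y\to\Hom(S^{(q)},(E/S)^{(q)})$ is therefore non-zero. Its kernel is a foliation, because the connection has zero curvature and zero $p$-curvature. This contradicts (a).
\end{proof}

\subsection{A criterion for bigness}

\begin{theorem}\label{criterion}
Suppose given constants $a,b>0$ and a number $h(Y)>0$ for each quotient $Y$ of $X$, such that for every $Y$:
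\begin{enumerate}
\item[(i)] $h(Y/\FF)\le p\,h(Y)$ for each foliation $\FF$ on $Y$;
\item[(ii)] $k(Y)/k$ has a transcendence basis with $\sum\hgt(f_i)\le b\,h(Y)$;
\item[(iii)] $\delta(Y)\ge a\,h(Y)$.
\end{enumerate}
Then $d(K_X+D)\ge(1-1/p)\,a\,h(X)$.
\end{theorem}

\begin{proof}
Put $\rho(Y)=\kappa(Y)/h(Y)$. By (ii) and \ref{lower}, $\rho(Y)\ge-2b$ for all $Y$. If the conclusion fails, choose $\epsilon>0$ with $\rho(X)\le\epsilon<(1-1/p)a$.

Let $Y$ be any quotient with $\rho(Y)\le\epsilon$. By (iii) there is a foliation $\FF$ with $(p-1)c(\FF)\ge p\epsilon\,h(Y)$. Then \ref{canonical} gives
\[
\kappa(Y/\FF)\le(\rho(Y)-\epsilon)\,p\,h(Y)\le(\rho(Y)-\epsilon)\,h(Y/\FF),
\]
where the second inequality uses (i) and $\rho(Y)-\epsilon\le0$. Thus $\rho(Y/\FF)\le\rho(Y)-\epsilon$. Starting from $X$ and repeating this step, we make $\rho$ arbitrarily negative, a contradiction.
\end{proof}

\section{The families of interest}\label{sec:families}

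\subsection{Variation and reduction}

We describe a family by its generic fibre. A \emph{curve} is smooth, projective, geometrically connected and of genus at least $2$.

\begin{definition}
A curve or abelian variety over $K$ has \emph{maximal variation} if, over $\bar K$, it does not descend to an algebraically closed subfield $k_1\supset k$ of transcendence degree less than $n$. An abelian variety has \emph{maximal variation up to isogeny} if no abelian variety isogenous to it over $\bar K$ descends to such a subfield.
\end{definition}

For curves and polarized abelian varieties, maximal variation means that the moduli map is generically finite.

\begin{stmt}\label{ordinary}
Let $A$ have dimension $g$ and $p$-rank at least $g-1$. If $A$ has maximal variation, then it has maximal variation up to isogeny.
\end{stmt}

\begin{proof}
Let $B_{\bar K}\to A_{\bar K}$ be an isogeny, with $B$ over an algebraically closed subfield $k_1$. The \'etale and multiplicative parts of its kernel are defined over $k_1$. The remaining part lies in a formal group of dimension at most $1$ defined over $k_1$, so it is a Frobenius kernel of that group. Hence $A_{\bar K}$ descends to $k_1$.
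\end{proof}

Call an abelian variety $A/K$ \emph{semistable} if it has semi-abelian reduction at every prime divisor of $X$. We then write $E_A$ for the bundle of invariant differentials of its N\'eron model, $\Delta_A$ for the sum of the prime divisors of bad reduction, and $Z_A$ for the sum of the prime divisors of good reduction at which the Newton polygon is not the generic one. The last sum is finite by \cite{KatzSlope}, Thm.~2.3.1.

We use the following facts from \cite{SGA7}, Exp.~IX. Semistable and good reduction can be read from the action of inertia on a Tate module, so they are unaffected by isogenies and by purely inseparable extensions. For semistable $A$, the formation of $E_A$ commutes with finite base change, including Frobenius. Finally, $A$ is semistable if $A[N]$ is constant for some $N\ge3$ prime to $p$.

Say that $A$ is \emph{tame along $D$} if $K(A[\ell])/K$ is tamely ramified along $D$ for some odd prime $\ell\ne p$; this holds if $A$ is semistable. A curve is tame if its Jacobian is.

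\begin{stmt}\label{tame}
Let $A$ be tame along $D$ and have good reduction outside $D$. Let $\pi:X'\to X$ be the normalization in $K(A[\ell])$, and let $D'$ be the reduced preimage of $D$. If $K_{X'}+D'$ is big, so is $K_X+D$.
\end{stmt}

\begin{proof}
By the Hurwitz formula $K_{X'}+D'=\pi^*(K_X+D)$. So $\pi^*(m(K_X+D)-\Theta)$ is effective for some $m\ge1$, and we apply $\pi_*$.
\end{proof}

\subsection{Modular forms}

A \emph{level} of $A$ is an integer $N$ prime to $p$, with $N=1$ or $N\ge3$, such that $A[N]$ is constant.

\begin{stmt}\label{forms}
There is an integer $w=w(g,p)>0$ such that, for every $X$ and $d$ and every semistable principally polarized $G/K$ of dimension $g$:
\begin{enumerate}
\item[(a)] if $G$ has maximal variation, then $K/k$ has a transcendence basis of elements of height at most $w\deg E_G$, and $\deg E_G>0$;
\item[(b)] if $N$ is a level of $G$, then $d(Z_G)+N\,d(\Delta_G)\le w\deg E_G$.
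\end{enumerate}
\end{stmt}

\begin{proof}
Let $\Ag_g^*$ be the minimal compactification of the moduli space over $k$ (\cite{FC}, V.2). It has a very ample bundle $\OO(1)$ whose sections are modular forms of some weight $w$. The moduli map $\phi:X\to\Ag_g^*$ satisfies $\phi^*\OO(1)=(\det E_G)^w$ and sends $\Delta_G$ to the boundary. For a Newton polygon $\nu$, let $W_\nu$ be the union of the boundary and of the points whose polygon is a proper specialization of $\nu$. These finitely many sets are closed \cite{KatzSlope}. Replacing $\OO(1)$ by a power, we may suppose that each of them is an intersection of hyperplane sections.

A ratio of two sections of $\phi^*\OO(1)$ has height at most $w\deg E_G$. This gives the first claim of (a), and the second follows from \ref{positive-height}.

For (b), let $\nu$ be the polygon of $G$. Choose a section $s$ of $\OO(1)$ vanishing on $W_\nu$ with $\phi^*s\ne0$. Then $\phi^*s$ vanishes on $Z_G$ and on $\Delta_G$. If $N\ge3$, then $\phi$ factors through the map of toroidal compactifications $\bar\Ag_{g,N}\to\bar\Ag_g$, under which the boundary divisor pulls back to $N$ times the boundary divisor (\cite{FC}, IV.6). So $\operatorname{div}(\phi^*s)\ge Z_G+N\Delta_G$.
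\end{proof}

\subsection{Quadratic differentials on a family of curves}

The next proof uses the trace of Frobenius in the manner of Patakfalvi \cite{Pat}, together with an argument of Tango \cite{Tango}.

\begin{stmt}\label{quadratic}
Let $C/K$ be a curve of maximal variation with a stable model $\pi:\mathcal C\to X$, and let $\omega$ be the relative dualizing sheaf. Then $\mu_{\min}(\pi_*\omega^2)>0$.
\end{stmt}

\begin{proof}
Put $E_m=\pi_*\omega^m$ and $\mu_m=\mu_{\min}(E_m)$. The relative Frobenius $F:\mathcal C\to\mathcal C^{(q)}$ pulls back the dualizing sheaf to $\omega^q$. Its trace therefore gives morphisms
\[
\tau_{q,m}:E_{qm+1}\to E_{m+1}^{(q)}\qquad(m\ge1).
\]
These are generically surjective. Indeed, by composition it is enough to take $q=p$. The dual map is then $H^1(C^{(p)},\omega^{-m})\to H^1(C,\omega^{-pm})$. Since $F_*\OO/\OO$ embeds in $F_*\omega$, its kernel is a subquotient of $H^0(C,\omega^{1-pm})=0$. It follows that $q\mu_{m+1}\ge\mu_{qm+1}$. With $\nu=\liminf\mu_m/m$, we get $\mu_{m+1}\ge m\nu$ for all $m\ge1$.

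For $a,b\ge3$ the product $E_a\otimes E_b\to E_{a+b}$ is generically surjective (\cite{Mum}, Thm.~6). By \ref{tensor} we have $\mu_{a+b}\ge\mu_a+\mu_b$, and so $\nu\ge\mu_3/3$. Thus $\nu$ is finite and $3\nu\ge\mu_3\ge2\nu$. Hence $\nu\ge0$, and $\mu_m\ge0$ for all $m\ge2$.

Now $E_1$ is the Hodge bundle of the Jacobian, so $\deg E_1>0$ by Torelli's theorem and \ref{forms}(a). Let $S$ be the first step of its Harder--Narasimhan filtration; then $\mu(S)>0$. Choose $0\ne s\in S$, with divisor $\Gamma$ on $C_{\bar K}$. Let $q_0$ be a power of $p$ exceeding all multiplicities of $\Gamma$. The trace of the $q_0$-Frobenius sends $t^{q_0-1}dt$ to $dt$ for a local parameter $t$, so $F_*(\omega(-\Gamma))\to\omega$ is onto. By Serre vanishing, for a large power $q_1$ of $p$ and $q=q_0q_1$, the map $\tau_{q_0,q_1}$ is still onto when restricted to
\[
H^0(\omega^{q+1}(-\Gamma))=s\cdot H^0(\omega^q).
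\]
Composing with $\tau_{q_1,1}^{(q_0)}$ gives a generically surjective morphism $S\otimes E_q\to E_2^{(q)}$. Therefore $q\mu_2\ge\mu(S)+\mu_q>0$.
\end{proof}

\subsection{The de Rham bundle of an abelian variety}

Let $Y$ be a quotient of $X$. In this subsection, abelian varieties are over $k(Y)$, are semistable, and have good reduction outside $D_Y$.

\begin{stmt}\label{deRham}
$H^1_{\mathrm{dR}}(B)$ extends, functorially in $B$, to a bundle $H_B$ on $Y$ with the following properties, in which kernels and images are those of sheaves.
\begin{enumerate}
\item[(a)] There is an exact sequence $0\to E_B\to H_B\to E_{B^\vee}^*\to0$.
\item[(b)] The Gauss--Manin connection $\nabla$ has logarithmic poles along $D_Y$.
\item[(c)] Frobenius and Verschiebung give morphisms $F:H_B^{(p)}\to H_B$ and $V:H_B\to H_B^{(p)}$, with $\ker F=\im V=E_B^{(p)}$ and $\im F=\ker V$.
\item[(d)] If $\phi:B\to B'$ and $\psi:B'\to B$ are isogenies with $\psi\phi=p$, then $\ker\phi^*=\im\psi^*$ and $\ker\psi^*=\im\phi^*$.
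\end{enumerate}
Moreover $\deg H_B=0$ and $\deg E_B=\deg E_{B^\vee}$.
\end{stmt}

\begin{proof}
The bundle is the reduction modulo $p$ of the logarithmic Dieudonn\'e crystal; see \cite{BBM} for good reduction, and \cite{KT}, \S4 or \cite{MP}, \S1 in general. We recall the lattice at a prime divisor with completed local ring $R=k'[[t]]$. Uniformize $B$ by a $1$-motive $[\Lambda\to\widetilde B]$, where $\widetilde B$ is the Raynaud extension. Its period map is, functorially, the product of a map $\Lambda\to\widetilde B(R)$ and a map to the torus given by powers of $t$ (\cite{Ray}, \S4.5). The first factor is a $1$-motive over $R$. The Dieudonn\'e module of its $p$-divisible group is free over $W'[[t]]$, where $W'$ is a Cohen ring of $k'$ and Frobenius sends $t$ to $t^p$. The reduction of this module is the lattice. The second factor changes only the connection, by a term with a simple pole $dt/t$.

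This gives (a) and (b). If two maps between free $W'[[t]]$-modules have both composites equal to $p$, then modulo $p$ the kernel of each is the image of the other; this gives (c) and (d). By (c) we have $\deg H_B=\deg H_B^{(p)}=p\deg H_B$, and the last assertions follow.
\end{proof}

\begin{stmt}\label{isogeny}
Let $M\subset H_B$ be a $k(Y)$-subspace with $F(M^{(p)})\subset M$ and $V(M)\subset M^{(p)}$.
\begin{enumerate}
\item[(a)] The derivations $\xi$ with $\nabla_\xi M\subset M$ form a foliation.
\item[(b)] If $M$ is stable under $\nabla$, there is an isogeny $B\to B'$ over $k(Y)$, of $p$-power degree, with $\deg E_{B'}=\deg E_B-(1-1/p)\deg M$.
\end{enumerate}
\end{stmt}

\begin{proof}
Write $E,H$ for $E_B,H_B$. The derivations in (a) form a subspace closed under brackets. Let $\xi$ be one of them, and let $\theta_\xi:E\to H/E$ be induced by $\nabla_\xi$. Katz's formula (\cite{Katz}, Thm.~3.2) states that
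\[
\nabla_\xi^{\,p}-\nabla_{\xi^p}=\pm F\circ\theta_\xi^{(p)}\circ V.
\]
Now $V$ maps $M$ into $(M\cap E)^{(p)}$, the map $\theta_\xi$ takes $M\cap E$ into $(M+E)/E$, and $F$ maps $((M+E)/E)^{(p)}$ into $M$. So $\nabla_{\xi^p}M\subset M$, which proves (a).

For (b), the preimage of $M$ in the Dieudonn\'e crystal of $B$ over $k(Y)$ is again a Dieudonn\'e crystal. Over a field with a finite $p$-basis, such crystals are anti-equivalent to $p$-divisible groups (\cite{dJ95}, Main Theorem~1). We obtain isogenies $\phi:B\to B'$ and $\psi:B'\to B$ with $\psi\phi=p$, such that $\phi^*:H'\to H$ has generic image $M$. Here $E',H'$ are the bundles attached to $B'$. By \ref{deRham}(d), $\phi^*H'=M$ as sheaves, and $\psi^*$ identifies $Q=H/M$ with $\ker\phi^*$, compatibly with $F$.

Let $u:E'\to E$ and $F_Q:Q^{(p)}\to Q$ be the induced maps. By \ref{deRham}(c),
\begin{align*}
\ker F_Q&\simeq(\ker\phi^*)^{(p)}\cap E'^{(p)}=(\ker u)^{(p)},\\
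\coker F_Q&=H/(\phi^*H'+\ker V)\simeq E^{(p)}/u^{(p)}E'^{(p)}=(\coker u)^{(p)}.
\end{align*}
Taking first Chern classes gives $(1-p)\deg Q=p(\deg E-\deg E')$. Since $\deg Q=-\deg M$, this is (b).
\end{proof}

\subsection{Heights in an isogeny class}\label{sub:class}

Let $A/K$ be semistable of dimension $g$, with maximal variation up to isogeny. Take $D=\Delta_A$, and let $N$ be a level of $A$. For a quotient $Y$, let $\II(Y)$ consist of the abelian varieties $B/k(Y)$ for which there is an isogeny $A\to B_K$ of $p$-power degree. This class is non-empty, since $A^{(q)}$ descends to $K^q$. Its members are semistable, with good reduction outside $D_Y$. Put
\[
h(Y)=\inf_{B\in\II(Y)}\deg E_B\qquad\text{and}\qquad w_1=8\,w(8g,p).
\]

\begin{stmt}\label{class}
For every quotient $Y$ we have
\[
w_1h(Y)\ge d(Z_A)+N\,d(\Delta_A)>0,
\]
and $h$ satisfies (i) and (ii) of Theorem \ref{criterion}, with $b=2nw_1$.
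\end{stmt}

\begin{proof}
Let $B\in\II(Y)$. By Zarhin's trick $G=(B\times B^\vee)^4$ has a principal polarization, and $\deg E_G=8\deg E_B$ by \ref{deRham}. If $G_{\bar K}$ descends to an algebraically closed subfield, so does its abelian subvariety $B_{\bar K}$. Hence $G$ has maximal variation. By \ref{forms}(a), $\deg E_B>0$ and $k(Y)$ has a transcendence basis of elements of height at most $w_1\deg E_B$. The variety $G_K$ has level $N$, and its divisors $Z$ and $\Delta$ are those of $A$. So \ref{forms}(b) gives the first inequality.

Remove from $X$ the support of $Z_A+\Delta_A$ and a suitable closed set of codimension $2$. On the remaining open set $U$ we have an abelian scheme with constant Newton polygon. By Oort and Zink (\cite{OZ}, Thm.~2.1), it has an isogeny of $p$-power degree to an abelian scheme $B/U$ such that $B[p^\infty]$ is filtered by $p$-divisible groups whose layers $\Gamma_i$ satisfy $\Gamma_i\simeq\Gamma_i^{(q)}$, for some $q>1$. Then $(\det E_B)^{q-1}$ is trivial on $U$, so its class on $X$ is supported on $Z_A+\Delta_A$. Since $\deg E_B>0$, we get $d(Z_A+\Delta_A)>0$.

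As $h(Y)>0$, we may choose $B\in\II(Y)$ with $\deg E_B\le2h(Y)$; this gives (ii). For any $B\in\II(Y)$, the twist $B^{(p)}$ descends to $k(Y)^p\subset k(Y/\FF)$, and its Hodge bundle has degree $p\deg E_B$; this gives (i).
\end{proof}

The idea of lowering the height by an isogeny taken from a Harder--Narasimhan filtration appears, for the Lie algebra of $B$, in Yuan's paper \cite{Yuan}. We apply it to $H_B$.

\begin{stmt}\label{szpiro}
For every quotient $Y$ we have $h(Y)\le g\,p^{2g-1}\delta(Y)$.
\end{stmt}

\begin{proof}
Choose $B\in\II(Y)$ with $(1-\frac1{2g})\deg E_B<h(Y)$. Let $\ell_1>\dots>\ell_s$ be the distinct slopes of $H=H_B$. Then $s\le2g$ and $\ell_1\ge\deg E_B/g>0$, while $\ell_s<0$ because $\deg H=0$. We claim that
\[
(*)\qquad\ell_i\le p\max(\ell_{i+1},0)+\delta(Y)\qquad\text{for }1\le i<s.
\]

Suppose that $(*)$ fails for some $i$, and let $M\subset H$ be the step with slopes $\ell_1,\dots,\ell_i$. Then $\ell_i>0$ and $\ell_i-\ell_{i+1}>\delta(Y)$, so $M$ is defined over $k(Y)$ by \ref{gap}(b). Since $p\ell_i>\ell_{i+1}$ and $\ell_i>p\ell_{i+1}$, the maps $M^{(p)}\to H/M$ and $M\to(H/M)^{(p)}$ induced by $F$ and $V$ vanish. By \ref{deRham}(b), the connection gives a morphism $T_Y\to\Hom(M,H/M)$. Its kernel is a foliation by \ref{isogeny}(a), so it vanishes by \ref{gap}(a). Now \ref{isogeny}(b) provides $B'\in\II(Y)$ with
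\[
\deg E_{B'}\le\deg E_B-\tfrac12\deg M\le\deg E_B-\tfrac12\ell_1\le\bigl(1-\tfrac1{2g}\bigr)\deg E_B<h(Y).
\]
This is impossible, and $(*)$ follows.

By descending induction, $(*)$ gives $\ell_1\le(1+p+\dots+p^{2g-2})\delta(Y)\le p^{2g-1}\delta(Y)$. Finally $h(Y)\le\deg E_B\le g\ell_1$.
\end{proof}

\section{Main results}\label{sec:main}

Throughout, $X$ is a normal projective variety of dimension $n\ge1$ over an algebraically closed field of characteristic $p>0$, and $D$ is a reduced divisor on $X$. Conditions on reduction are imposed only at prime divisors.

\subsection{Families of curves}

\begin{theorem}\label{main-curves}
Let $C$ be a curve of genus $g\ge2$ over $k(X)$ which has good reduction outside $D$, is tame along $D$, and has maximal variation. Then $K_X+D$ is big.
\end{theorem}

\begin{proof}
By \ref{tame}, we may suppose that the $\ell$-torsion of the Jacobian is constant. Then $C$ defines a point $x\in\mathcal M(K)$, where $\mathcal M$ is the fine moduli scheme over $\mathbf F_p$ of curves with a basis of the $\ell$-torsion. This scheme is \'etale over the stack $\mathcal M_g$, and has a projective compactification carrying a stable curve (\cite{dJ96}, 2.24).

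Fix a degree function $d$. By \ref{duality}, it is enough to verify the hypotheses of Theorem \ref{criterion}. For $e\in\Z$ let $x_e\in\mathcal M(K_\infty)$ be obtained by raising the affine coordinates of $x$ to the power $p^e$. For a quotient $Y$ there is a least $e=e(Y)$ with $x_e\in\mathcal M(k(Y))$, since $x$ is not constant and $\bigcap_qK^q=k$. Put $h(Y)=p^{e(Y)}$.

Condition (i) holds because $k(Y)^p\subset k(Y/\FF)$. By maximal variation the coordinates of $x$ include a transcendence basis $f_1,\dots,f_n$. The elements $f_i^{p^{e(Y)}}$ show that (ii) holds with $b=\sum\hgt(f_i)$.

For (iii), let $a=\mu_{\min}(\pi_*\omega^2)$, computed for $C$; it is positive by \ref{quadratic}. The point $x_{e(Y)}$ defines a stable curve over $Y$. Over $X$, one of this curve and the stable model of $C$ is a Frobenius twist of the other. So it is smooth outside $D_Y$, and its bundle $S$ of quadratic differentials has $\mu_{\min}(S)=a\,h(Y)$. The logarithmic cotangent bundle of $\overline{\mathcal M}_g$ is $\pi_*\omega^2$ (\cite{HM}, \S2). Hence the differential of the moduli map is a morphism
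\[
T_Y\to\Hom(S,\OO).
\]
Its kernel consists of the derivations which kill the coordinates of $x_{e(Y)}$, and is a foliation. It is not all of $T_Y$, for otherwise those coordinates would be $p$-th powers in $k(Y)$, contrary to the choice of $e(Y)$. Now \ref{gap}(a) gives $a\,h(Y)\le\delta(Y)$.
\end{proof}

\subsection{Families of abelian varieties}

Put $N_0=N_0(g,p)=16\,g\,p^{2g}\,w(8g,p)$, with $w$ as in \ref{forms}.

\begin{stmt}\label{quantitative}
Let $A/k(X)$ be semistable of dimension $g$, with maximal variation up to isogeny, and let $N$ be a level of $A$. Then $N_0(K_X+\Delta_A)-Z_A-N\Delta_A$ is big.
\end{stmt}

\begin{proof}
Fix a degree function $d$, and take $D=\Delta_A$ and $h$ as in \S\ref{sub:class}. By \ref{class} and \ref{szpiro}, Theorem \ref{criterion} applies with $a=1/(gp^{2g-1})$. It gives $h(X)\le g\,p^{2g}\,d(K_X+\Delta_A)$. Using \ref{class} once more,
\[
N_0\,d(K_X+\Delta_A)\ge2w_1h(X)>d(Z_A+N\Delta_A).
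\]
The result now follows from \ref{duality}.
\end{proof}

\begin{theorem}\label{main-abelian}
Let $A$ be an abelian variety of dimension $g$ over $k(X)$, with maximal variation up to isogeny.
\begin{enumerate}
\item[(a)] If $A$ has good reduction outside $D$ and is tame along $D$, then $K_X+D$ is big.
\item[(b)] If $A[N]$ is constant for some $N\ge N_0(g,p)$ prime to $p$, then $K_X$ is big.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), \ref{tame} allows us to suppose that $A[\ell]$ is constant, so that $A$ is semistable. Then $K_X+\Delta_A$ is big by \ref{quantitative}, and $D\ge\Delta_A$. In (b), $A$ is semistable, and $N_0K_X$ is the sum of the big divisor of \ref{quantitative} and the effective divisor $Z_A+(N-N_0)\Delta_A$.
\end{proof}

\begin{remark}
Neither the tameness nor the words ``up to isogeny'' can be omitted. In characteristic $2$, the curve $y^2+xy=x^3+t$ is ordinary, non-isotrivial and smooth over $\mathbf P^1\setminus\{0,\infty\}$; see \cite{Al}. The surfaces of Moret-Bailly \cite{MB} have maximal variation, good reduction on all of $\mathbf P^1$, and every level prime to $p$.
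\end{remark}

\subsection{Subvarieties of Siegel varieties}

Let $N\ge3$ be prime to $p$, and let $\Ag_{g,N}$ be the moduli space over $k$ of principally polarized abelian varieties with symplectic level $N$ structure. Given a rational map $X\dashrightarrow\Ag_{g,N}$, write $\Delta$ for the sum of the prime divisors of $X$ which go to the boundary.

\begin{theorem}\label{siegel}
Let $X\dashrightarrow\Ag_{g,N}$ be generically finite onto its image, and suppose that the image contains a point of $p$-rank at least $g-1$. Then $K_X+\Delta$ is big. If $N\ge N_0(g,p)$, then $K_X$ is big.
\end{theorem}

\begin{proof}
The $p$-rank can only drop under specialization. So \ref{ordinary} and Theorem \ref{main-abelian} apply to the generic fibre.
\end{proof}

For subvarieties of small codimension no condition on the $p$-rank is needed.

\begin{theorem}\label{small-codim}
Let $X$ be birational to a subvariety of codimension $r$ of $\Ag_{g,N}$. If
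\[
(r+1)(p-1)<(g+1)(p-2),
\]
then $K_X+\Delta$ is big. This applies whenever $r\le g-1$ and $p\ge g+3$.
\end{theorem}

\begin{proof}
Fix a degree function $d$. Let $E$ and $H$ be the bundles of the universal abelian variety, and let $\alpha_1,\dots,\alpha_g$ be the slopes of $E$, with multiplicity. Let $P$ be the sum of the positive $\alpha_i$, and $-P'$ the sum of the negative ones. By \ref{forms}(a), $P>0$.

Since $H$ is an extension of $E^*$ by $E$, each subspace of $H$ has degree at most $P+P'$. On the other hand $F$ embeds $(E^*)^{(p)}$ in $H$, and $(E^*)^{(p)}$ has a subspace of degree $pP'$. Thus $(p-1)P'\le P$, and
\[
\deg E=P-P'\ge\frac{p-2}{p-1}\,P.
\]

As in \cite{Al}, we use the Kodaira--Spencer map $\Sym^2E\to\Omega_X(\log\Delta)$. It is generically surjective, and its kernel $S$ has dimension $r$. By \ref{tensor}, $\Sym^2E$ has a filtration with semistable layers whose slopes, with multiplicity, are the $\alpha_i+\alpha_j$ for $i\le j$. So $\deg S$ is at most a sum of $r$ of these numbers, taken over distinct pairs. An index occurs at most $r+1$ times in $r$ distinct pairs, whence $\deg S\le(r+1)P$. Therefore
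\[
d(K_X+\Delta)\ge(g+1)\deg E-\deg S\ge\Bigl((g+1)\frac{p-2}{p-1}-(r+1)\Bigr)P>0,
\]
and we conclude by \ref{duality}.
\end{proof}

\begin{remark}
The constant $N_0$ is not explicit, because the weight $w$ is not. I do not know whether Theorem \ref{main-abelian}(b) holds with a bound independent of $p$.
\end{remark}

\end{document}
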